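# Pólya's conjecture for the third and fourth Dirichlet eigenvalues of arbitrary planar domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every planar open set $\Omega$ of finite area satisfies $\lambda_3(\Omega)|\Omega|\ge 13\pi$ and $\lambda_4(\Omega)|\Omega|>17.34\,\pi$. This settles the first two open cases of Pólya's conjecture for general planar domains. No regularity or topological assumption is made.

## 1. Introduction

Let $\Omega\subset\mathbb R^2$ be a nonempty open set of finite area, with Dirichlet eigenvalues $\lambda_1\le\lambda_2\le\cdots$. In 1954 Pólya conjectured that

$$\lambda_k(\Omega)\,|\Omega|\ge 4\pi k\qquad (k\ge1). \tag{1}$$

Throughout, $j=2.4048\ldots$ is the first zero of the Bessel function $J_0$, so $j^2=5.783\ldots$.

**Previous results.** Inequality (1) holds for all $k$ on tiling domains (Pólya [17]), and on disks, sectors and annuli (Filonov, Levitin, Polterovich and Sher [5, 6]). A recent preprint of Tang and Wang [19] proves it for bounded simply connected planar domains.

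For arbitrary domains, the Faber–Krahn inequality $\lambda_1|\Omega|\ge\pi j^2$ and the Krahn–Szegő inequality $\lambda_2|\Omega|\ge2\pi j^2$ give (1) for $k=1,2$; see [8]. Berezin [2] and Li–Yau [12] proved (1) with the right side multiplied by $1/2$. This factor was improved by Wang and Xie [20], and raised to $2/3$ by Speciel [18]. To my knowledge, (1) was open for general planar domains for every $k\ge3$, and the best general bound for $\lambda_3$ and $\lambda_4$ was the one inherited from $\lambda_2$.

The minimizers of $\lambda_3|\Omega|$ and $\lambda_4|\Omega|$ are conjectured to be a disk and a union of two disks. Only local minimality is known [21, 4].

**Theorem.** *Every nonempty open set $\Omega\subset\mathbb R^2$ of finite area satisfies*

$$\lambda_3(\Omega)|\Omega|\ge13\pi,\qquad \lambda_4(\Omega)|\Omega|\ge3\pi j^2,\qquad \lambda_6(\Omega)|\Omega|\ge4\pi j^2 .$$

*In particular, Pólya's inequality (1) holds strictly for $k=3$ and $k=4$.*

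The table compares the values of $\lambda_k|\Omega|/\pi$, truncated to two decimals.

| $k$ | previous general bound | Pólya | this paper | conjectured minimum |
|---|---|---|---|---|
| 3 | 11.56 | 12 | **13** | 14.68 |
| 4 | 11.56 | 16 | **17.34** | 20.46 |
| 6 | 16 | 24 | **23.13** | – |

The bounds for $k=3,4$ exceed Pólya's, so they also improve on (1) for simply connected domains. We do not prove (1) for any $k\ge5$, and we do not identify the minimizers.

**Method.** The starting point is the reformulation underlying the work of Mazzoleni, Trey and Velichkov [15, Lemma 3.1] (see also [3]):

$$\lambda_2(\Omega)=\min_{u\in H^1_0(\Omega),\ u^\pm\neq0}\ \max\left\{\frac{\int|\nabla u^+|^2}{\int (u^+)^2},\ \frac{\int|\nabla u^-|^2}{\int (u^-)^2}\right\}. \tag{2}$$

It replaces an eigenvalue by two disjoint phases of low energy. We show that a bound on a higher eigenvalue produces two such phases in every cell of a convex partition with prescribed angles at infinity.

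For even $k$, planarity prevents the two phases from both using the same corner of a cell, and this costs area. For $k=3$ we obtain three concurrent lines with two phases on each side. These force too much area into three strips.

Several tools are borrowed:

- The partition argument follows the equivariant method for fans and power diagrams [1, 11].
- Ham-sandwich arguments were used for eigenvalue bounds by Funano [7].
- The relative isoperimetric argument is that of Lions and Pacella [13].
- The Riccati estimate in Section 4 is a form of the classical vector-field method; see Hersch [9].

## 2. Notation

All functions are real, and $u^\pm=\max(\pm u,0)$. For measurable $A\subset\mathbb R^2$ put

$$q_A(u)=\int_A\big(|\nabla u|^2-u^2\big),\qquad q=q_{\mathbb R^2}.$$

Then $q_A(u)=q_A(u^+)+q_A(u^-)$, and the maps $u\mapsto u^\pm$ are continuous in $H^1$.

If $\lambda_k(\Omega)<1$, the min–max principle gives a $k$-dimensional space $V\subset C_c^\infty(\Omega)$ on which $q$ is negative definite. We give $V$ the inner product $-q$.

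An open set $Q\subset\mathbb R^2$ **carries two phases** if some $u\in C_c^\infty(\Omega)$ satisfies

$$q_Q(u^+)<0\quad\text{and}\quad q_Q(u^-)<0 .$$

No condition is imposed on $\partial Q$. Formula (2) says that $\lambda_2(\Omega)<1$ exactly when $\mathbb R^2$ carries two phases.

A **cell of opening** $\gamma\in(0,\pi]$ is a nonempty intersection $Q$ of finitely many open half-planes whose recession cone $\{\xi:Q+\xi\subset Q\}$ is a sector of angle $\gamma$. Its boundary is a polygonal line homeomorphic to $\mathbb R$, with exterior angles adding up to $\pi-\gamma$.

## 3. The fourth and sixth eigenvalues

### 3.1. A partition with two phases in every cell

**Proposition 1.** *Let $k$ be even and $\lambda_k(\Omega)<1$. Then, up to a null set, the plane is a disjoint union of $k$ cells of opening $2\pi/k$, each carrying two phases.*

We use the following standard parity principle. Let a finite group $\Gamma$ act smoothly and freely on a compact $N$-manifold $M$ with boundary, and linearly on $\mathbb R^N$. Let $\Phi^0,\Phi:M\to\mathbb R^N$ be joined by an equivariant homotopy with no zeros on $\partial M$. If $\Phi^0$ is smooth, and its zeros are nondegenerate and form one orbit, then $\Phi$ has a zero.

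Indeed, equivariant maps are sections of a rank $N$ bundle over $M/\Gamma$. If $\Phi$ had no zero, the zero set of a generic smooth perturbation of the homotopy would be a compact 1-manifold with exactly one boundary point. See [10] for the transversality theorem used here.

*Proof of Proposition 1.* Indices $n$ run over $\mathbb Z/k$. Let $\mathbb R^k_0=\{t\in\mathbb R^k:\sum t_n=0\}$. For $\theta\in\mathbb R/2\pi\mathbb Z$ put $\theta_n=\theta+2\pi n/k$ and $e_n=(\cos\theta_n,\sin\theta_n)$. For $t\in\mathbb R^k_0$ define

$$C_n(\theta,t)=\{x:\ x\cdot e_n+t_n>x\cdot e_l+t_l\ \text{ for all } l\ne n\}.$$

These are cells of opening $2\pi/k$, and they partition the plane up to a null set.

Let $S(V)=\{u\in V:q(u)=-1\}$ and

$$M=S(V)\times(\mathbb R/2\pi\mathbb Z)\times\{t\in\mathbb R^k_0:|t|\le\rho\}.$$

Define a continuous map $\Phi=(d,m):M\to\mathbb R^k\times\mathbb R^k_0$ by

$$d_n=q_{C_n}(u^+)-q_{C_n}(u^-),\qquad m_n=-q_{C_n}(u)-\tfrac1k .$$

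Source and target both have dimension $2k-1$.

Let $\mathsf S$ be the cyclic shift, $(\mathsf St)_n=t_{n+1}$. The group $\mathbb Z_2\times\mathbb Z_k$ acts freely on $M$, with generators

$$u\mapsto-u,\qquad(\theta,t)\mapsto(\theta+2\pi/k,\mathsf St).$$

The map $\Phi$ is equivariant when these generators act on the target by $(d,m)\mapsto(-d,m)$ and $(d,m)\mapsto(\mathsf Sd,\mathsf Sm)$.

To construct $\Phi^0$, write $k=2h$ and choose orthonormal coordinates $(a_0,a_1,b_1,\dots,a_{h-1},b_{h-1},b_h)$ on $V$. Put $\Phi^0=(d^0,t)$, where

$$d^0_n=a_0+\sum_{l=1}^{h-1}\big(a_l\cos l\theta_n+b_l\sin l\theta_n\big)+b_h\sin h\theta_n .$$

This map is equivariant. The vectors $(1)_n$, $(\cos l\theta_n)_n$, $(\sin l\theta_n)_n$ for $1\le l<h$, and $((-1)^n)_n$ form a basis of $\mathbb R^k$ depending smoothly on $\theta$. In this basis $d^0$ has coordinates

$$(a_0,a_1,b_1,\dots,a_{h-1},b_{h-1},\ b_h\sin h\theta).$$

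So the zeros of $\Phi^0$ are given by $b_h=\pm1$, $\theta\in\frac{2\pi}k\mathbb Z$ and $t=0$. They are nondegenerate and form one orbit.

Let all functions of $V$ be supported in $\{|x|\le L\}$, and take $\rho>2L\sqrt k$. Suppose $|t|=\rho$, and let $t_n$ be the smallest coordinate. Then $t_n<0$ and $\max_l t_l-t_n>2L$. Hence $C_n$ misses $\{|x|\le L\}$, and $m_n=-1/k<0$. The linear homotopy from $\Phi^0$ to $\Phi$ therefore has no zero on $\partial M$.

Thus $\Phi$ has a zero. At that zero, $q_{C_n}(u^+)=q_{C_n}(u^-)=-1/(2k)$ for every $n$. ∎

### 3.2. A Krahn–Szegő inequality in a cell

For a compact polygonal set $G\subset\overline Q$, let $P(G)$ be the length of $\partial G\cap Q$. Let $I(G)$ be the smallest closed subarc of $\partial Q$ containing $G\cap\partial Q$; it may be empty. Let $\tau(G)$ be the sum of the exterior angles of $Q$ at the vertices in $I(G)$.

**Lemma 2.** *In a cell $Q$ of opening $\gamma$,*

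$$P(G)^2\ge2\big(\pi-\tau(G)\big)|G|\ge2\gamma|G|.$$

*Proof.* Let $W\supset Q$ be the intersection of the half-planes corresponding to those closed sides of $Q$ that meet $I(G)$. If $I(G)$ is empty, use any one side. Then $W$ is a cell of opening $\alpha=\pi-\tau(G)\ge\gamma$, and $\partial G\cap W=\partial G\cap Q$.

Let $Z$ be the intersection of the recession cone of $W$ with the closed unit disk, so that $|Z|=\alpha/2$. The set $G+\varepsilon Z$ lies in $\overline W$ and within distance $\varepsilon$ of $G$. With the Brunn–Minkowski inequality this gives

$$\big(|G|^{1/2}+\varepsilon|Z|^{1/2}\big)^2\le|G+\varepsilon Z|\le|G|+\varepsilon P(G)+O(\varepsilon^2).$$

Compare the terms of order $\varepsilon$. ∎

Let $v\ge0$ be continuous, piecewise affine and compactly supported on $\overline Q$. A **level component** of $v$ is a connected component of $\{v\ge t\}$, where $t>0$ is not a value of $v$ at a vertex of the subdivision. Level components are compact polygonal sets.

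**Lemma 3.** *Let $\alpha>0$. If $q_Q(v)<0$ and every level component satisfies $P(G)^2\ge2\alpha|G|$, then $|\{v>0\}|>\alpha j^2/2$.*

*Proof.* This is the usual proof of the Faber–Krahn inequality. Put $\mu(t)=|\{v>t\}|$. Summing over components gives $P(\{v\ge t\})^2\ge2\alpha\mu(t)$ for almost every $t>0$.

Let $v^*$ be the radially nonincreasing function on $\mathbb R^2$ with $|\{v^*>t\}|=\frac{2\pi}\alpha\mu(t)$. It is Lipschitz, because $-\mu'\ge\sqrt{2\alpha\mu}/\|\nabla v\|_\infty$. The coarea formula and the Cauchy–Schwarz inequality give

$$\int_Q|\nabla v|^2\ge\int_0^{\max v}\frac{2\alpha\mu(t)}{|\mu'(t)|}\,dt=\frac\alpha{2\pi}\int|\nabla v^*|^2,\qquad \int_Qv^2=\frac\alpha{2\pi}\int (v^*)^2 .$$

Hence $q(v^*)<0$. The disk $\{v^*>0\}$ therefore has radius greater than $j$, which is the claim. ∎

**Proposition 4.** *If a cell $Q$ of opening $\gamma\in[\pi/3,\pi]$ carries two phases, then*

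$$|\Omega\cap Q|\ge\tfrac12(\pi+\gamma)j^2 .$$

*Proof.* Take $u$ with $q_Q(u^\pm)<0$, and replace it by its piecewise affine interpolant on a fine triangulation. This keeps the support in $\Omega$ and preserves both strict inequalities.

Choose connected components $D_1$ of $\{u>0\}\cap\overline Q$ and $D_2$ of $\{u<0\}\cap\overline Q$ such that $v_i=|u|\mathbf 1_{D_i}$ satisfies $q_Q(v_i)<0$. Suppose for contradiction that

$$|D_1|+|D_2|\le\tfrac12(\pi+\gamma)j^2. \tag{3}$$

Lemmas 2 and 3 give $|D_i|>\gamma j^2/2$ for $i=1,2$. By (3) and $\gamma\ge\pi/3$,

$$|D_i|<\tfrac12\pi j^2<3|D_{3-i}|. \tag{4}$$

Call a level component $G$ of $v_i$ *enclosing* if $D_{3-i}$ lies in a bounded component $F$ of $\overline Q\setminus G$. In that case $|F|\ge|G|/3$ by (4). Each edge of $\partial G\cap Q$ borders either $F$ or another component of $\overline Q\setminus G$, so $P(G)=P(\overline F)+P(F\cup G)$. By Lemma 2,

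$$P(G)\ge\sqrt{2\gamma|G|}\Big(\sqrt{\tfrac13}+\sqrt{\tfrac43}\Big)=\sqrt{6\gamma|G|}\ge\sqrt{2\pi|G|}. \tag{5}$$

Let $\tau_i$ be the largest value of $\tau(G)$ among the non-enclosing level components of $v_i$, with $\tau_i=0$ if there are none. The maximum exists because $\tau$ takes finitely many values. By Lemma 2 and (5), every level component of $v_i$ satisfies $P(G)^2\ge2(\pi-\tau_i)|G|$. Lemma 3 then gives

$$|D_i|>\tfrac12(\pi-\tau_i)j^2. \tag{6}$$

We claim that non-enclosing level components $G_1$ of $v_1$ and $G_2$ of $v_2$ have disjoint arcs $I(G_1)$ and $I(G_2)$. Otherwise an endpoint $p$ of one arc, say $I(G_1)$, lies in the other. Since $p\in D_1$, it lies strictly between the endpoints of $I(G_2)$.

Those endpoints are joined by a path in $G_2$. In the closed topological disk $\overline Q\cup\{\infty\}$, that path separates $p$ from $\infty$. So the component of $\overline Q\setminus G_2$ containing $p$ is bounded. It contains the connected set $D_1$, and therefore $G_2$ is enclosing. This proves the claim.

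The exterior angles of $Q$ add up to $\pi-\gamma$, so the claim gives $\tau_1+\tau_2\le\pi-\gamma$. Adding the two inequalities (6) now contradicts (3). ∎

### 3.3. Proof of the theorem for $k=4,6$

If $k\in\{4,6\}$ and $\lambda_k(\Omega)<1$, Propositions 1 and 4 give

$$|\Omega|\ge k\cdot\tfrac12\Big(\pi+\frac{2\pi}k\Big)j^2=\Big(1+\frac k2\Big)\pi j^2 .$$

Apply this to dilates of $\Omega$ whose $k$-th eigenvalue tends to $1$ from below. Since $\lambda_k|\Omega|$ is invariant under dilation, both bounds follow. ∎

## 4. The third eigenvalue

### 4.1. Three concurrent lines

**Proposition 5.** *If $\lambda_3(\Omega)<1$, there are three concurrent lines, at mutual angles $\pi/3$, such that each of the six half-planes they bound carries two phases.*

*Proof.* Here $\dim V=3$. For a unit vector $e$ and $t\in\mathbb R$ put $H(e,t)=\{x:x\cdot e<t\}$. Let $\nu(e,t)$ be the middle eigenvalue of the form $-q_{H(e,t)}$ on $(V,-q)$.

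The function $\nu$ is continuous. It equals $1$ for large positive $t$ and $0$ for large negative $t$, uniformly in $e$. Since $q_{H(e,t)}+q_{H(-e,-t)}=q$, we have

$$\nu(-e,-t)=1-\nu(e,t).$$

Suppose that $\nu(e,t)=\frac12$, and let $H$ be either half-plane bounded by $\{x\cdot e=t\}$. Then $q_H$ is negative definite on a two-dimensional subspace of $V$. On the unit circle of that subspace, the odd continuous function $u\mapsto q_H(u^+)-q_H(u^-)$ has a zero. There $q_H(u^\pm)=\frac12q_H(u)<0$, so $H$ carries two phases.

It remains to find three concurrent lines with $\nu=\frac12$. The function

$$F(e,t)=(1+|t|)\big(2\nu(e,t)-1\big)$$

satisfies $F(-e,-t)=-F(e,t)$, and $F(e,t)-t$ is bounded. Identify $\mathbb R^2$ with $\mathbb C$ and put $\omega=\exp(2\pi i/3)$. For $(\zeta_1,\zeta_2)\in S^3\subset\mathbb C^2$ with $\zeta_1\ne0$, define

$$\Psi_n(\zeta_1,\zeta_2)=|\zeta_1|\,F\!\left(\omega^n\frac{\zeta_1}{|\zeta_1|},\ \frac{\operatorname{Re}(\bar\omega^n\zeta_2)}{|\zeta_1|}\right),\qquad n=0,1,2 .$$

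This extends continuously to $\zeta_1=0$ by $\Psi_n=\operatorname{Re}(\bar\omega^n\zeta_2)$, and these three numbers do not all vanish.

The map $\Psi:S^3\to\mathbb R^3$ is odd. By the Borsuk–Ulam theorem [14] it has a zero, necessarily with $\zeta_1\neq0$. The three corresponding lines have $\nu=\frac12$, and all pass through the point $\zeta_1\zeta_2/|\zeta_1|^2$. ∎

### 4.2. A phase of small area concentrates near the line

From now on, $R=9/5$.

**Proposition 6.** *Let $H=\{(x,y):x>0\}$. Let $v$ be a compactly supported Lipschitz function on $\mathbb R^2$ with $q_H(v)<0$, and put $E=\{v\ne0\}\cap H$. If $|E|\le4.33\,\pi$, then*

$$4\,|E\cap\{x<R\}|+|E|\ge11.2\,\pi .$$

*Proof.* Put $K=\frac{3\sqrt3}2=2.598\ldots$ and $\eta=\frac{29}{30}$, so that $\eta R=1.74$.

Choose $L>R$ such that $v=0$ for $x\ge L$. Let $\ell(x)$ be the measure of the slice $\{y:(x,y)\in E\}$. For $\varepsilon>0$ put

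$$z(x)=\frac{\ell(x)}\pi+\varepsilon,\qquad a=\int_0^Rz,\qquad s=\int_0^Lz .$$

Since $K+1.74>4.338$, we have $s<K+1.74$ for small $\varepsilon$. It suffices to prove $4a+s\ge11.2$ for such $\varepsilon$, and then let $\varepsilon\to0$.

**Step 1: a differential equation.** Let $\phi$ be the Lipschitz solution on $[0,L]$ of

$$\phi'=1-\frac{\cos^2\phi}{z^2},\qquad\phi(0)=0 .$$

We have $\phi'>0$ wherever $|\cos\phi|<\varepsilon$, so $\phi>-\pi/2$ throughout.

We claim that $\phi$ reaches $\pi/2$. Otherwise $f=\tan\phi$ is Lipschitz on $[0,L]$, with $f(0)=0$ and $f'=1+f^2-z^{-2}$. Every interval in the slice at $x$ has length at most $\pi z(x)$, so Wirtinger's inequality gives $\int v_y^2\,dy\ge z^{-2}\int v^2\,dy$. Integrating over $(0,L)\times\mathbb R$, and by parts in $x$, we obtain

$$0\le\iint(v_x+fv)^2=\iint\big(v_x^2+(z^{-2}-1)v^2\big)\le q_H(v)<0 .$$

This contradiction proves the claim.

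Let $T\le L$ be the first point where $\phi=\pi/2$. On $[0,T]$ put

$$c=\cos\phi,\qquad\sigma=\sin\phi,\qquad p=\phi',\qquad g=z-\tfrac12\sigma' .$$

Then $\sigma(0)=0$ and $\sigma(T)=1$. Almost everywhere we have $p<1$, $\sigma'=cp$ and $z=c(1-p)^{-1/2}$.

**Step 2: pointwise inequalities.** Since $p\sqrt{1-p}\le1/K$ for $p<1$,

$$z\ge K\sigma'. \tag{7}$$

Next we show that

$$(1-p)^{-1/2}-\tfrac p2\ge\eta+\tfrac34(p^+)^2\qquad(p<1). \tag{8}$$

For $p\le0$ the left side is at least $1$, by convexity. For $0\le p<1$ use the binomial series. Its cubic coefficient is $\frac5{16}$, and each later coefficient is at least $\frac78$ times the preceding one. Since $p(1-\frac78p)\le\frac27$,

$$(1-p)^{-1/2}-\tfrac p2\ge1+\tfrac38p^2+\tfrac5{16}\,\frac{p^3}{1-\frac78p}\ge1+\tfrac38p^2+\tfrac{35}{32}p^4 .$$

Finally $\frac1{30}-\frac38p^2+\frac{35}{32}p^4>0$, because its discriminant as a quadratic in $p^2$ is $\frac9{64}-\frac7{48}<0$. This proves (8).

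Put $w=\sigma+\sigma^3/12$. Since $1+\sigma^2/4\le(1-\sigma^2)^{-1/4}=c^{-1/2}$, we have $\big((w')^+\big)^2\le c\,(p^+)^2$. Therefore (8) and (7) give

$$g\ge\eta c+\tfrac34\big((w')^+\big)^2\ge0,\qquad g\ge\big(K-\tfrac12\big)(\sigma')^+ . \tag{9}$$

**Step 3: intervals where $\sigma$ has one sign.** Let $J\subset[0,T]$ be a closed interval of length at most $R$. Suppose that either

- $\sigma\ge0$ on $J$ and $\sigma$ vanishes at the left endpoint, or
- $\sigma\le0$ on $J$ and $\sigma$ vanishes at the right endpoint.

We claim that

$$\int_Jg\ge\eta|J|. \tag{10}$$

If $\max_J|\sigma|\ge\frac56$, then $\int_J(\sigma')^+\ge\frac56$ in both cases. By (9),

$$\int_Jg\ge\tfrac56\big(K-\tfrac12\big)>1.74\ge\eta|J| .$$

Otherwise $c>\sqrt{11}/6>0.55$ on $J$. The function $(1+c)(7-c^2)$ is increasing on $[0,1]$, so

$$w^2\ge\sigma^2\Big(1+\frac{\sigma^2}6\Big)=(1-c)\,\frac{(1+c)(7-c^2)}6\ge1.73\,(1-c).$$

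Let $U(x)$ be the integral of $(w')^+$ over the interval between $x$ and the specified endpoint. In both cases $|w|\le U$, $|U'|=(w')^+$, and $U$ vanishes at that endpoint. Wirtinger's inequality with one free endpoint gives

$$\int_J\big((w')^+\big)^2\ge\Big(\frac\pi{2R}\Big)^2\int_JU^2\ge\frac34\cdot1.73\int_J(1-c).$$

Since $\frac9{16}\cdot1.73>\eta$, inequality (9) yields $\int_Jg\ge\eta\int_Jc+\eta\int_J(1-c)$. This is (10).

**Step 4: summation.** If $R\le b\le T$ and $\sigma(b)\ge0$, then

$$\int_0^bz\ge1.74+\tfrac12\sigma(b). \tag{11}$$

To see this, decompose $\{x\in(0,b):\sigma(x)\ne0\}$ into its component intervals. The function $\sigma$ vanishes at the left endpoint of each positive component and at the right endpoint of each negative component.

If some component has length at least $R$, apply (10) to the subinterval of length $R$ adjacent to that endpoint, and use $g\ge0$ elsewhere. Otherwise apply (10) to every component, and use $g\ge\eta$ on $\{\sigma=0\}$. Either way $\int_0^bg\ge\eta R$, which is (11).

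**Step 5: conclusion.** If $T\le R$, then (7) gives $s\ge a\ge K$, so $4a+s\ge5K>11.2$.

Now let $T>R$. If $\sigma(R)<0$, there is $b\in(R,T)$ with $\sigma(b)=0$. Then (11) on $[0,b]$ and (7) on $[b,T]$ give $s\ge1.74+K$, contrary to the choice of $\varepsilon$.

Hence $\sigma(R)\ge0$. By (11) and (7),

$$a\ge1.74+\tfrac12\sigma(R),\qquad s-a\ge K\big(1-\sigma(R)\big)\ge\tfrac52\big(1-\sigma(R)\big).$$

Therefore $4a+s=5a+(s-a)\ge8.7+2.5=11.2$. ∎

### 4.3. Proof of the theorem for $k=3$

Suppose that $\lambda_3(\Omega)|\Omega|<13\pi$. After a dilation, $|\Omega|=13\pi$ and $\lambda_3(\Omega)<1$. Take the three lines of Proposition 5, and let $S_0,S_1,S_2$ be the strips of half-width $R$ around them.

Fix one of the lines. Each of its two sides carries two phases. This gives four disjoint sets $E_1,\dots,E_4\subset\Omega$, each of the form $\{v>0\}\cap H$ with $v\ge0$ and $q_H(v)<0$.

Reflect $v|_H$ evenly across the line and apply the Faber–Krahn inequality. This gives $|E_i|\ge\pi j^2/2$ for each $i$. Since $j^2>5.78$,

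$$|E_i|\le13\pi-\tfrac32\pi j^2<4.33\,\pi .$$

Proposition 6 thus applies to all four sets. Adding the four inequalities gives $4|\Omega\cap S_n|+13\pi\ge44.8\,\pi$, that is,

$$|\Omega\cap S_n|\ge7.95\,\pi\qquad(n=0,1,2). \tag{12}$$

Any two of the strips meet in a rhombus of area $8R^2/\sqrt3$. Because the lines are concurrent, all three meet in a regular hexagon of area $2\sqrt3R^2$. With $N=\sum_n\mathbf 1_{S_n}$, it follows that

$$\sum_n|\Omega\cap S_n|-|\Omega|\le\int_{\mathbb R^2}(N-1)^+=3\cdot\frac{8R^2}{\sqrt3}-2\sqrt3R^2=6\sqrt3R^2<33.7 .$$

By (12), the left side is at least $23.85\,\pi-13\pi=10.85\,\pi>34$. This contradiction completes the proof of the theorem. ∎
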